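\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Sign changes of cubic Dedekind zeta functions]{Sign changes of cubic Dedekind zeta functions on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that a positive proportion of the zeros of the Dedekind zeta function of any non-Galois cubic field lie on the critical line and have odd order. The same is true of the product of any Dirichlet $L$-function with the $L$-function of any holomorphic or Maa\ss{} newform.
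\end{abstract}

\maketitle

\section{Introduction}

A completed $L$-function is real on the critical line, up to a constant factor, and it changes sign there at its zeros of odd order. For an $L$-function $F$, let $N_F(T)$ count the nontrivial zeros $\beta+i\gamma$ with $0<\gamma\le T$, with multiplicity. Let $N_F^{\mathrm{odd}}(T)$ count the distinct ones that have $\beta=\frac12$ and odd order, and put
\[
\kappa_F=\liminf_{T\to\infty}\frac{N_F^{\mathrm{odd}}(T)}{N_F(T)}.
\]
One expects that $\kappa_F=1$ when $F$ has no repeated factor. Hardy \cite{Hardy} found infinitely many sign changes for the Riemann zeta function, and Selberg \cite{Selberg} showed that $\kappa_\zeta>0$. The work of Levinson \cite{Levinson} and Conrey \cite{Conrey} led to $\kappa_\zeta>\frac25$. This year Alp\"oge and Furman \cite{AF}, in an argument which they attribute to the AI system Claude, obtained $\kappa_\zeta>\frac23$ by making Montgomery's pair correlation method \cite{Mont73} unconditional. Lamzouri \cite{Lamzouri} gave a second proof.

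In degree two, Hafner \cite{Hafner1,Hafner2} extended Selberg's theorem to cusp forms of level one. Conrey, Ghosh, and Gonek \cite{CGG} showed, assuming the Riemann hypothesis, that a positive proportion of the zeros of the zeta function of a quadratic field are simple. To our knowledge, $\kappa_F>0$ has not been proved unconditionally for any $F$ of degree three without a repeated factor. The mollified mean square on which the methods of Selberg and Levinson rest is in that case comparable in difficulty to the sixth moment of $\zeta(s)$. We prove the following.

\begin{theorem}\label{thm:main}
Let $\chi$ be a primitive Dirichlet character, possibly trivial, and let $f$ be a holomorphic or Maa\ss{} cuspidal newform of any level and nebentypus. Then $F(s)=L(s,\chi)L(s,f)$ satisfies $\kappa_F\ge\frac{3}{1120}$.
\end{theorem}

If $K$ is a non-Galois cubic field, then $\zeta_K(s)/\zeta(s)$ is the $L$-function of an irreducible dihedral representation. By the work of Hecke and Maa\ss{}, it is therefore the $L$-function of a cuspidal newform.

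\begin{corollary}\label{cor:cubic}
For every non-Galois cubic field $K$, the number of sign changes of the completed Dedekind zeta function on the critical line up to height $T$ is $\asymp T\log T$ as $T\to\infty$.
\end{corollary}

The theorem also applies to the symmetric square $L$-function of any elliptic curve over $\mathbb{Q}$ with complex multiplication. Our method does not reach cyclic cubic fields or cuspidal $L$-functions of degree three.

The factor $L(s,\chi)$ already supplies $F$ with many critical zeros. The difficulty is that the sign changes of $L(s,f)$ might cancel those of $L(s,\chi)$. A comparison of counts would exclude this if we knew that more than half of the zeros of $L(s,f)$ are sign changes, but that is far beyond what has been proved.

We start from the matrices of \cite{AF}, which are finite sections of Weil's quadratic form. As in that paper and in the earlier work of Bombieri \cite{Bombieri}, we use the fact that a pair of zeros off the line contributes a form with at most one positive eigenvalue. The new ingredient is an inequality for two such matrices at once (Proposition \ref{prop:matrix}). It uses the dimension of the space on which they act, which plays no role in the rank--trace inequality of \cite{AF}. With the simplest test function our inequality gives exactly $\kappa_F\ge0$. We obtain a positive proportion by varying the test function, as Montgomery and Taylor \cite{Mont75} did for simple zeros.

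\section{A lower bound with a free weight}

Fix $\chi$ and $f$ as in Theorem \ref{thm:main}. The symbol $\varpi$ stands for either one, and we write $d_\chi=1$ and $d_f=2$ for the degrees. We normalize $L(s,\varpi)$ so that the critical line is $\re(s)=\frac12$, and we set
\[
L(s,f)=\sum_{n\ge1}\frac{\lambda_f(n)}{n^s},\qquad
-\frac{L'}{L}(s,\varpi)=\sum_{n\ge2}\frac{\Lambda_\varpi(n)}{n^s}.
\]
The standard facts that follow may be found in \cite[Chapter 5]{IK}. The completed $L$-function
\[
\xi(s,\varpi)=q_\varpi^{s/2}L_\infty(s,\varpi)L(s,\varpi)
\]
is entire, except for simple poles at $0$ and $1$ when $\varpi$ is the trivial character. It is a constant multiple of $\overline{\xi(1-\bar s,\varpi)}$. Its zeros $\rho=\beta+i\gamma$ are the nontrivial zeros of $L(s,\varpi)$. They satisfy $0\le\beta\le1$, and the map $\rho\mapsto1-\bar\rho$ preserves them together with their multiplicities. Counting with multiplicity,
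\begin{equation}\label{eq:count}
\#\{\rho:0<\gamma\le T\}=\frac{d_\varpi}{2\pi}T\log T+O(T),\qquad
\#\{\rho:|\gamma-t|\le1\}\ll\log(2+|t|).
\end{equation}

Let $\eta$ be a real, even, smooth function with compact support in $(-\frac12,\frac12)$, normalized so that $\psi=\eta^2$ has integral $1$. Define
\begin{equation}\label{eq:ab}
a(\psi)=\int_{-1/2}^{1/2}\psi(u)^2\,du,\qquad
b(\psi)=\int_{-1/2}^{1/2}\int_{-1/2}^{1/2}|u-v|\,\psi(u)\psi(v)\,du\,dv.
\end{equation}
Implied constants may depend on $\chi$, $f$, and $\eta$. The notation $o(\cdot)$ refers to $T\to\infty$ unless another variable is indicated, and $e(z)=e^{2\pi iz}$. Theorem \ref{thm:main} will come from a choice of $\psi$ in the next result, which we make in Section \ref{sec:choice}.

\begin{theorem}\label{thm:weight}
For every $\psi$ as above, the function $F(s)=L(s,\chi)L(s,f)$ satisfies
\[
\kappa_F\ge\frac{3}{40}\big(16-13a(\psi)-9b(\psi)\big).
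\]
\end{theorem}

\section{From sign changes to symmetric matrices}

For a square matrix $X$, put $\|X\|^2=\sum_{j,k}|X_{jk}|^2$. When $X$ is real and symmetric, $n_+(X)$ denotes the number of its positive eigenvalues, and $X\succeq0$ means that $X$ is positive semidefinite. We will use the observation that
\begin{equation}\label{eq:inertia}
n_+(X_1-X_2)\le\rank X_1\qquad\text{if }X_1,X_2\succeq0,
\end{equation}
which holds because the quadratic form $X_1-X_2$ is nonpositive on $\ker X_1$.

Let $T$ be large, and set
\[
\cL=\log T,\qquad
J=\Z\cap\Big(\frac{T\cL}{2\pi},\frac{2T\cL}{2\pi}\Big],\qquad
D=\#J=\frac{T\cL}{2\pi}+O(1).
\]
To a zero $\rho$ we attach the column vector $\mathbf v_\rho=(\phi(z_\rho-j))_{j\in J}\in\C^D$, where
\[
\phi(z)=\int_\R\eta(u)e(uz)\,du,\qquad
z_\rho=\frac{\cL}{2\pi i}\Big(\rho-\frac12\Big).
\]
Since $\eta$ is real and even, $\mathbf v_{1-\bar\rho}=\overline{\mathbf v_\rho}$. In particular, $\mathbf v_\rho$ is real if $\rho$ is on the critical line. In that case its entries are among the Fourier coefficients of $\eta(u)e(uz_\rho)$ on $[-\frac12,\frac12]$, so Bessel's inequality gives
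\begin{equation}\label{eq:unit}
\mathbf v_\rho^{\mathsf T}\mathbf v_\rho\le1.
\end{equation}

Let $\cZ_\varpi$ be the multiset of nontrivial zeros of $L(s,\varpi)$ with $T-\sqrt T<\gamma\le2T+\sqrt T$. By \eqref{eq:count}, its size is $d_\varpi D+o(D)$. Let $\cO_\varpi$ be the set of elements of $\cZ_\varpi$ that lie on the critical line and have odd multiplicity, each taken once. We define three real symmetric $D\times D$ matrices by
\[
G_\chi=\sum_{\rho\in\cZ_\chi}\mathbf v_\rho\mathbf v_\rho^{\mathsf T},\qquad
G_f=\sum_{\rho\in\cZ_f}\mathbf v_\rho\mathbf v_\rho^{\mathsf T},\qquad
S=\sum_{\rho\in\cO_\chi}\mathbf v_\rho\mathbf v_\rho^{\mathsf T},
\]
and we put
\[
s_0=\#(\cO_\chi\cap\cO_f),\qquad
s_1=\#(\cO_\chi\setminus\cO_f),\qquad
s_2=\#(\cO_f\setminus\cO_\chi).
\]
A zero of $F$ has odd order when exactly one of the two factors vanishes there to odd order. Hence, by \eqref{eq:count},
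\begin{equation}\label{eq:odd}
N_F^{\mathrm{odd}}(2T)-N_F^{\mathrm{odd}}(T)=s_1+s_2+O(\sqrt T\cL).
\end{equation}

\begin{lemma}\label{lem:inertia}
We have $S\succeq0$, and both $\rank S$ and $\tr S$ are at most $s_0+s_1$. Moreover,
\[
n_+(G_\chi-S)\le\frac{D-s_0-s_1}{2}+o(D),\qquad
n_+(G_f-S)\le D-\frac{s_0-s_2}{2}+o(D).
\]
\end{lemma}

\begin{proof}
The assertions about $S$ follow from \eqref{eq:unit}. Let $m_\varpi(\rho)$ denote the order of vanishing of $\xi(s,\varpi)$ at $\rho$. Suppose that $\rho\in\cZ_\varpi$ is off the line, and write $\mathbf v_\rho=\mathbf p+i\mathbf q$ with $\mathbf p,\mathbf q$ real. The pair $\{\rho,1-\bar\rho\}$ contributes
\[
2m_\varpi(\rho)\big(\mathbf p\mathbf p^{\mathsf T}-\mathbf q\mathbf q^{\mathsf T}\big)
\]
to $G_\varpi$. Thus it accounts for at least two zeros and gives at most one positive term of rank one.

For $\rho$ on the line, the coefficient of $\mathbf v_\rho\mathbf v_\rho^{\mathsf T}$ in $G_\chi-S$ is $m_\chi(\rho)-\mathbf 1_{\cO_\chi}(\rho)$. This is a nonnegative even integer, so it is at least $2$ if it is positive. By \eqref{eq:inertia},
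\[
n_+(G_\chi-S)\le\tfrac12(\#\cZ_\chi-s_0-s_1).
\]

The corresponding coefficient in $G_f-S$ is $m_f(\rho)-\mathbf 1_{\cO_\chi}(\rho)$. Let $\epsilon(\rho)$ be $-1$ on $\cO_f\cap\cO_\chi$, $1$ on $\cO_f\setminus\cO_\chi$, and $0$ elsewhere. Then $m_f(\rho)+\epsilon(\rho)$ is a nonnegative even integer, and it is positive whenever the coefficient is positive. A second application of \eqref{eq:inertia} gives
\[
n_+(G_f-S)\le\tfrac12(\#\cZ_f-s_0+s_2).\qedhere
\]
\end{proof}

We will bound one expression in $G_\chi$ and $G_f$ from both sides. The upper bound comes from the primes. It is a version for two $L$-functions of the mean square computed in \cite{AF}. Here $I$ is the identity matrix.

\begin{proposition}\label{prop:mean}
For fixed real $x$ and $y$ we have
\[
\limsup_{T\to\infty}\frac{\|xG_\chi+yG_f-2I\|^2}{D}
\le\int_{-1/2}^{1/2}\big((x+2y)\psi(u)-2\big)^2\,du+(x^2+y^2)\,b(\psi).
\]
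\end{proposition}

The lower bound is a statement of linear algebra.

\begin{proposition}\label{prop:matrix}
Let $A$, $B$, $S$ be any real symmetric $D\times D$ matrices with $S\succeq0$. Then
\begin{multline*}
\|A-2I\|^2+\|B-\tfrac12A-2I\|^2\\
\ge4\big(D-n_+(A-S)\big)+\frac{20}{9}\big(D-n_+(B-S)\big)-\frac83\tr S-\frac49\rank S.
\end{multline*}
\end{proposition}

\begin{proof}[Propositions \ref{prop:mean} and \ref{prop:matrix} imply Theorem \ref{thm:weight}]
Write $a=a(\psi)$, $b=b(\psi)$, and
\[
\Sigma=\|G_\chi-2I\|^2+\|G_f-\tfrac12G_\chi-2I\|^2.
\]
We apply Proposition \ref{prop:mean} with $(x,y)=(1,0)$ and with $(x,y)=(-\frac12,1)$. As $\psi$ has integral $1$, we obtain
\[
\frac{\Sigma}{D}\le(a+b)+\Big(\frac94a-2+\frac54b\Big)+o(1)=\frac{13a+9b}{4}-2+o(1).
\]
In the other direction, Proposition \ref{prop:matrix} and Lemma \ref{lem:inertia} give
\[
\Sigma\ge2(D+s_0+s_1)+\frac{10}{9}(s_0-s_2)-\frac{28}{9}(s_0+s_1)-o(D)
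=2D-\frac{10}{9}(s_1+s_2)-o(D).
\]
The number $s_0$ of shared sign changes has dropped out, and we are left with
\[
s_1+s_2\ge\frac{9}{40}(16-13a-9b)D-o(D).
\]
Now $N_F(2T)-N_F(T)\sim3D$ by \eqref{eq:count}. The theorem follows on inserting this and \eqref{eq:odd}, and summing over dyadic intervals.
\end{proof}

\section{Proof of Proposition \ref{prop:mean}}

\subsection{Preliminaries}

We need three classical tools. The first is the explicit formula \cite[Section 5.5]{IK}. Let $g\in C_c^\infty(\R)$ and $h(t)=\int_\R g(w)e^{iwt}\,dw$. Then
\begin{multline}\label{eq:explicit}
\sum_\rho h\Big(\frac{\rho-1/2}{i}\Big)
=r_\varpi\big(h(\tfrac i2)+h(-\tfrac i2)\big)+\frac1{2\pi}\int_\R h(t)\Omega_\varpi(t)\,dt\\
-\sum_{n\ge2}\frac{\Lambda_\varpi(n)g(\log n)+\overline{\Lambda_\varpi(n)}g(-\log n)}{\sqrt n}.
\end{multline}
The sum on the left runs over all nontrivial zeros with multiplicity. The constant $r_\varpi$ is $1$ for the trivial character and $0$ otherwise, and by Stirling's formula
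\begin{equation}\label{eq:stirling}
\Omega_\varpi(t)=\log q_\varpi+2\re\frac{L_\infty'}{L_\infty}(\tfrac12+it,\varpi)=d_\varpi\log(2+|t|)+O(1).
\end{equation}

The second is the asymptotic formula
\begin{equation}\label{eq:primes}
\sum_{n\le X}\frac{|x\Lambda_\chi(n)+y\Lambda_f(n)|^2}{n}
=\Big(\frac{x^2+y^2}{2}+o(1)\Big)(\log X)^2\qquad(X\to\infty).
\end{equation}
To verify it, note that the bound $|\Lambda_f(n)|\le2n^{7/64}\log n$ of Kim and Sarnak \cite[Appendix 2]{Kim} shows that the higher prime powers contribute $O(1)$. For the primes we apply partial summation to the prime number theorems for $\zeta(s)$, $L(s,f\times\bar f)$, and $L(s,f\otimes\bar\chi)$, namely
\[
\sum_{p\le X}\log p\sim X,\qquad
\sum_{p\le X}|\lambda_f(p)|^2\log p\sim X,\qquad
\sum_{p\le X}\lambda_f(p)\overline{\chi(p)}\log p=o(X);
\]
see \cite[Chapter 5]{IK}. This is the step that requires $f$ to be cuspidal.

The third is the large sieve inequality of Montgomery and Vaughan \cite[Theorem 1]{MV}, in its dual form. If the real numbers $\theta_r$ are at least $\Delta$ apart modulo $1$, then for any complex $c_r$,
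\begin{equation}\label{eq:sieve}
\sum_{k\in J}\Big|\sum_rc_re(-k\theta_r)\Big|^2\le(D+\Delta^{-1})\sum_r|c_r|^2.
\end{equation}

\subsection{The entries of $G_\varpi$}

Put $\alpha_n=(\log n)/\cL$ and
\[
P_\varpi(u,k)=\frac1{\cL}\sum_{n\ge2}
\frac{\Lambda_\varpi(n)\eta(u-\alpha_n)e(-k\alpha_n)+\overline{\Lambda_\varpi(n)}\eta(u+\alpha_n)e(k\alpha_n)}{\sqrt n}.
\]

\begin{lemma}\label{lem:entries}
For $j,k\in J$ we have
\[
(G_\varpi)_{jk}=\int_{-1/2}^{1/2}\big(d_\varpi\psi(u)-\eta(u)P_\varpi(u,k)\big)e\big((k-j)u\big)\,du
+O\Big(\frac{1}{\cL(1+|j-k|)^2}\Big).
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:explicit} with
\[
h(t)=\phi\Big(\frac{\cL t}{2\pi}-j\Big)\phi\Big(\frac{\cL t}{2\pi}-k\Big).
\]
On multiplying the two integrals that define the factors, we see that the corresponding $g$ is given by
\begin{equation}\label{eq:g}
g(\cL\alpha)=\frac{e(-k\alpha)}{\cL}\int_{-1/2}^{1/2}\eta(u)\eta(u-\alpha)e\big((k-j)u\big)\,du.
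\end{equation}
The sum over $n$ in \eqref{eq:explicit} therefore produces exactly the term containing $P_\varpi$.

Repeated integration by parts gives $\phi(z)\ll e^{\pi|\im z|}(1+|\re z|)^{-10}$. In particular,
\begin{equation}\label{eq:decay}
\phi(z)\ll T^{1/4}(1+|\re z|)^{-10}\qquad\text{if }|\im z|\le\frac{\cL}{4\pi}.
\end{equation}
If $\rho$ is a zero outside $\cZ_\varpi$, then $\gamma$ lies at a distance $R\ge\sqrt T$ from $[T,2T]$, and \eqref{eq:decay} shows that its contribution to \eqref{eq:explicit} is $O(T^{1/2}R^{-20})$. By \eqref{eq:count}, all such zeros together contribute $O(T^{-4})$. The bound \eqref{eq:decay} also gives $h(\pm\frac i2)\ll T^{-4}$. These errors are acceptable because $|j-k|\ll T\cL$.

Finally, the integral in \eqref{eq:explicit} equals
\[
\frac1{\cL}\int_\R\phi(w-j)\phi(w-k)\,\Omega_\varpi\Big(\frac{2\pi w}{\cL}\Big)\,dw.
\]
From \eqref{eq:stirling} we have $\Omega_\varpi(2\pi w/\cL)=d_\varpi\cL+O(1+|w-k|)$. Indeed, if $|w-k|\le D/2$, then $2\pi w/\cL\asymp T$; otherwise both $\cL$ and $\log(2+|w|)$ are $O(|w-k|)$. The term $d_\varpi\cL$ contributes $d_\varpi\cL g(0)$, which by \eqref{eq:g} is the term containing $\psi$. The remainder is $O(\cL^{-1}(1+|j-k|)^{-2})$ by the decay of $\phi$ on the real line.
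\end{proof}

\subsection{The mean square}

Define
\[
\Psi(u,k)=(x+2y)\psi(u)-2-\eta(u)\big(xP_\chi(u,k)+yP_f(u,k)\big).
\]
By Lemma \ref{lem:entries}, the matrix $xG_\chi+yG_f-2I$ differs by a matrix of norm $O(\sqrt D/\cL)$ from the matrix $M$ with entries
\[
M_{jk}=\int_{-1/2}^{1/2}\Psi(u,k)e\big((k-j)u\big)\,du.
\]
It is enough to bound $\|M\|^2$. Bessel's inequality, applied to each column, gives
\begin{equation}\label{eq:bessel}
\|M\|^2\le\int_{-1/2}^{1/2}\sum_{k\in J}|\Psi(u,k)|^2\,du.
\end{equation}

Choose $\delta\in(0,1)$ so that $\eta$ is supported in an interval of length $1-\delta$, and fix $u$. As a function of $k$, $\Psi(u,k)$ is a linear combination of terms $e(-k\theta)$ with $\theta=0$ or $\theta=\pm\alpha_n$. If $\eta(u)=0$, then only $\theta=0$ occurs. If $\eta(u)\ne0$, then every $\theta$ that occurs, including $0$, satisfies $\eta(u-\theta)\neq0$. These frequencies therefore lie in an interval of length $1-\delta$ containing $0$, and only $n\le T^{1-\delta}$ appear. For large $T$ they are at least $\Delta=(2\cL T^{1-\delta})^{-1}$ apart modulo $1$, and $\Delta^{-1}=o(D)$.

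We now apply \eqref{eq:sieve} for each $u$ in \eqref{eq:bessel}. Writing $C(\alpha)=\int_\R\psi(u)\psi(u-\alpha)\,du$, which is smooth, even, and supported in $(-1,1)$, we find that
\[
\frac{\|M\|^2}{D+\Delta^{-1}}
\le\int_{-1/2}^{1/2}\big((x+2y)\psi(u)-2\big)^2\,du
+\frac{2}{\cL^2}\sum_{n\ge2}\frac{|x\Lambda_\chi(n)+y\Lambda_f(n)|^2}{n}\,C(\alpha_n).
\]
By \eqref{eq:primes} and partial summation, the last term tends to
\[
2(x^2+y^2)\int_0^1\alpha\,C(\alpha)\,d\alpha=(x^2+y^2)\,b(\psi).
\]
This proves the proposition. \qed

\section{Proof of Proposition \ref{prop:matrix}}

We test the two matrices against projections onto subspaces where their quadratic forms are bounded above. Lamzouri \cite{Lamzouri} uses a related device for a single form.

Let $E$ be the span of the eigenvectors of $A-S$ with nonpositive eigenvalue, and let $V$ be the corresponding space for $B-S$. Put
\[
U=E\cap V^\perp,\qquad W=E\cap\ker S,
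\]
and let $u,v,w$ be the dimensions of $U,V,W$. Then
\begin{equation}\label{eq:dims}
\begin{gathered}
\dim E=D-n_+(A-S),\qquad v=D-n_+(B-S),\\
u\ge\dim E-v,\qquad w\ge\dim E-\rank S.
\end{gathered}
\end{equation}
Let $\Pi_U,\Pi_V,\Pi_W$ be the orthogonal projections onto these spaces. From the definitions,
\begin{equation}\label{eq:traces}
\tr(A\Pi_U)\le\tr(S\Pi_U),\qquad
\tr(B\Pi_V)\le\tr(S\Pi_V),\qquad
\tr(A\Pi_W)\le0.
\end{equation}
Because $U$ and $V$ are orthogonal, we also have
\begin{equation}\label{eq:orth}
\tr(X\Pi_U)+\tr(X\Pi_V)\le\tr X\qquad\text{for every }X\succeq0.
\end{equation}

Real symmetric matrices satisfy $\|X\|^2\ge2\tr(XY)-\|Y\|^2$. We use this for the two pairs
\begin{align*}
X_1&=2I-A, & Y_1&=\tfrac43\Pi_U+\tfrac23\Pi_V+\tfrac23\Pi_W,\\
X_2&=2I+\tfrac12A-B, & Y_2&=\tfrac43\Pi_V.
\end{align*}
The coefficients are chosen so that $\tr(A\Pi_V)$, over which we have no control, cancels. By \eqref{eq:traces} and by \eqref{eq:orth} with $X=S$,
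\begin{align*}
2\tr(X_1Y_1)+2\tr(X_2Y_2)
&=\tfrac{16}{3}u+8v+\tfrac83w-\tfrac83\tr(A\Pi_U)-\tfrac83\tr(B\Pi_V)-\tfrac43\tr(A\Pi_W)\\
&\ge\tfrac{16}{3}u+8v+\tfrac83w-\tfrac83\tr S.
\end{align*}
By \eqref{eq:orth} with $X=\Pi_W$, and since $\tr(\Pi_W\Pi_V)\ge0$,
\begin{align*}
\|Y_1\|^2+\|Y_2\|^2
&=\tfrac{16}{9}u+\tfrac{20}{9}v+\tfrac49w+\tfrac{16}{9}\tr(\Pi_W\Pi_U)+\tfrac89\tr(\Pi_W\Pi_V)\\
&\le\tfrac{16}{9}u+\tfrac{20}{9}v+\tfrac{20}{9}w.
\end{align*}
Subtracting and then inserting the inequalities in \eqref{eq:dims}, we conclude that
\[
\|X_1\|^2+\|X_2\|^2\ge\tfrac{32}{9}u+\tfrac{52}{9}v+\tfrac49w-\tfrac83\tr S
\ge4\dim E+\tfrac{20}{9}v-\tfrac83\tr S-\tfrac49\rank S,
\]
which is the required bound. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:choice}

Theorem \ref{thm:weight} remains valid when $\psi$ is an even polynomial that is positive on $[-\frac12,\frac12]$ and has integral $1$ there. To see this, multiply $\sqrt\psi$ by smooth even cutoffs increasing to the indicator function of $(-\frac12,\frac12)$, and renormalize. The integrals \eqref{eq:ab} converge by dominated convergence.

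The constant function has $a=1$ and $b=\frac13$, so it gives $16-13a-9b=0$. We therefore perturb it, taking
\[
\psi(u)=1+c\,p(u),\qquad p(u)=\tfrac1{12}-u^2,\qquad 0\le c\le1.
\]
In what follows, all integrals are over $[-\frac12,\frac12]$. We have $\int p=0$ and $\int p^2=\frac1{180}$. From $\int|u-v|\,dv=u^2+\frac14$ we get
\[
\iint|u-v|\,p(u)\,du\,dv=-\frac1{180}.
\]
The primitive $\frac u{12}-\frac{u^3}{3}$ of $p$ vanishes at both endpoints, so two integrations by parts give
\[
\iint|u-v|\,p(u)p(v)\,du\,dv=-2\int\Big(\frac u{12}-\frac{u^3}{3}\Big)^2du=-\frac1{3780}.
\]
Consequently
\[
a(\psi)=1+\frac{c^2}{180},\qquad
b(\psi)=\frac13-\frac{c}{90}-\frac{c^2}{3780},
\]
and
\[
16-13a(\psi)-9b(\psi)=\frac{c}{10}-\frac{22c^2}{315}.
\]
At $c=\frac34$ the right-hand side is $\frac1{28}$, and Theorem \ref{thm:weight} yields
\[
\kappa_F\ge\frac3{40}\cdot\frac1{28}=\frac{3}{1120}.
\]
This proves Theorem \ref{thm:main}, and Corollary \ref{cor:cubic} follows from it and \eqref{eq:count}. \qed

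\end{document}
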